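\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{Remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\B{\mathbb{B}}
\def\cH{\mathcal{H}}
\def\cG{\mathcal{G}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fix}{Fix}

\title[Homotopy classes without Morse--Bott representatives]{Stable Hamiltonian structures that are not homotopic to Morse--Bott ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in every odd dimension at least seven there is a closed manifold with infinitely many homotopy classes of stable Hamiltonian structures, none of which has a Morse--Bott (in particular, a non-degenerate) representative. Hence the reduction to the Morse--Bott case, on which Cieliebak and Volkov base symplectic field theory in dimension three, is impossible in general, however large a deformation one allows. The proof rests on a persistence theorem: certain invariant copies of the unit tangent bundle of a hyperbolic three-manifold survive every stable homotopy, together with the linearized dynamics normal to them.
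\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed oriented manifold of dimension $2n+1$. A one-form $\lambda$ and a closed two-form $\omega$ define a \emph{stable Hamiltonian structure} if $\lambda\wedge\omega^n>0$ and $\ker\omega\subset\ker d\lambda$. The \emph{Reeb field} $R$ is the section of $\ker\omega$ with $\lambda(R)=1$. A \emph{stable homotopy} is a smooth path of such structures along which the class $[\omega]$ does not change. Symplectic field theory \cite{EGH, BEHWZ} is meant to assign invariants to stable homotopy classes. Its moduli spaces, however, are set up only when the closed Reeb orbits are non-degenerate, or at least come in Morse--Bott families (Definition \ref{def:MB}). One therefore has to know that a given class has a representative of this kind.

For contact forms and symplectic mapping tori, a generic perturbation provides one. In general the difficulty is that perturbations destroy stability. Cieliebak, Frauenfelder and Paternain showed that stability is not an open condition, and pointed out the threat this poses to holomorphic curve theories \cite{CFP}; see \cite{C, CEP} for hypersurfaces in dimension four. Cieliebak and Volkov proved that in dimension three non-degenerate structures are not $C^2$-dense in any stable homotopy class \cite{CV}. Cardona and Gironella extended this to a wide range of classes in all dimensions, and also showed that stable hypersurfaces are not $C^3$-dense in ambient dimension at least eight \cite{CG}.

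These results concern small perturbations, and they leave the foundations of the theory intact. Indeed, in dimension three every stable Hamiltonian structure is stably homotopic to a Morse--Bott one, and this is how symplectic field theory is defined there, granting transversality \cite{CV}. As far as we know, the corresponding question has remained open in all higher dimensions. Our main result answers it negatively in every dimension from seven on.

\begin{theorem}\label{thm:main}
Let $(F,\omega_F)$ be a closed connected symplectic manifold of dimension $2k\geq 2$. There is a closed hyperbolic three-manifold $N$, depending only on $k$, such that $M=N\times S^2\times F$ carries infinitely many stable homotopy classes, none of which contains a Morse--Bott stable Hamiltonian structure.

Moreover, there is one Morse--Bott structure on $M$ whose two-form is cohomologous to the two-forms of all these classes, and homotopic to them through two-forms of maximal rank.
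\end{theorem}

The second assertion says that the obstruction is not of a formal nature. The first implies that, in any symplectic manifold, a hypersurface inducing one of these structures is not stably isotopic to a Morse--Bott hypersurface. Dimension five is not covered, see Remark \ref{rem:five}.

The robust obstructions of \cite{CG} come from normal hyperbolicity, which can be lost during a large deformation. We need invariant submanifolds that cannot be removed at all. Let $B$ be the unit tangent bundle of $N$. We call \emph{core} an invariant copy of $B$ that carries the stable Hamiltonian structure of \cite{CFP} and has a flat normal bundle. The holonomy of this bundle is the \emph{type} of the core. A type is \emph{admissible} if it is irreducible, infinitesimally rigid and of slow growth. Precise statements are in Definitions \ref{def:core} and \ref{def:adm}.

\begin{theorem}\label{thm:persist}
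Let $(\lambda_t,\omega_t)_{t\in[0,1]}$ be a stable homotopy on a closed manifold $M$ equipped with a map $\pi\colon M\to B$. Let $j_1,\dots,j_m$ be cores of $(\lambda_0,\omega_0)$ of admissible types and with distinct images. Then $(\lambda_1,\omega_1)$ has cores $j_1',\dots,j_m'$ with distinct images, such that each $j_i'$ is homotopic to $j_i$ and has the same type.
\end{theorem}

Cores of admissible type are not normally hyperbolic. They persist because they are integral manifolds of a distribution that is canonically attached to the pair $(d\lambda,\omega)$, and whose curvature is controlled by the dynamics. To deduce Theorem \ref{thm:main}, we construct two homotopic cores and an element $\gamma\in\pi_1N$ with trivial holonomy on the first core but not on the second. In a Morse--Bott structure, the closed orbit of class $\gamma$ in the first core would extend to a closed family meeting the first core once and missing the second. An intersection argument rules this out.

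Several ingredients have precedents. The structure on $B$, and the observation that its stable perturbations are conformal along the stable and unstable bundles, come from \cite{CFP}. The rigidity of the flow on $B$ under such perturbations is a local version of results of Ghys, Kanai and Sadovskaya \cite{Gh, Ka, Sa}. The role of first cohomology is modeled on Stowe's theorem on fixed points of group actions \cite{St}. Killing twisted homology by Dehn surgery is in the spirit of Cooper and Long \cite{CL}.

\medskip
\textbf{Organization of this paper.} Section \ref{s:pre} describes the hyperbolic model and defines cores. Theorem \ref{thm:persist} is proved in Section \ref{s:persist}. In Section \ref{s:constr} we give the obstruction to being Morse--Bott, construct the examples, and prove Theorem \ref{thm:main}.

\section{Preliminaries}\label{s:pre}

\subsection{Stable Hamiltonian structures}

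We write $\varphi_T$ for the time $T$ map of the Reeb flow.

\begin{defi}\label{def:MB}
A stable Hamiltonian structure is \emph{Morse--Bott} if for every $T>0$ the components of $\Fix(\varphi_T)$ are closed submanifolds, with tangent spaces $\ker(d\varphi_T-\mathrm{id})$, on which $\omega$ has constant rank.
\end{defi}

Non-degenerate structures are Morse--Bott. The condition on the rank will play no role in our obstruction.

A flow-invariant tensor on the bundle $TM/\R R\cong\ker\lambda$ is called \emph{basic}. Both $\omega$ and $d\lambda$ are basic, and so is the endomorphism $A$ defined by
$$d\lambda(v,w)=\omega(Av,w).$$
It is self-adjoint for $\omega$, so its generalized eigenspaces are mutually $\omega$-orthogonal. The coupling functions of \cite{CG} are symmetric functions of its eigenvalues. We will use its eigenspaces as well.

\subsection{The hyperbolic model}\label{ss:model}

Let $G=PSL(2,\C)$ and let $N=\Gamma\backslash\mathbb H^3$ be a closed oriented hyperbolic three-manifold. Fix $o\in\mathbb H^3$ and put $|\gamma|=d(o,\gamma o)$ for $\gamma\in\Gamma$. The frame bundle of $N$ is $\Gamma\backslash G$, and its unit tangent bundle is $B=\Gamma\backslash G/S^1\cong N\times S^2$. Write the Maurer--Cartan form of $G$ as
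$$\begin{pmatrix}\theta/2&\xi_+\\ \xi_-&-\theta/2\end{pmatrix},$$
and let $X,I,e_1,\dots,e_4$ be the frame dual to the real and imaginary parts of $\theta,\xi_+,\xi_-$. Then $I$ generates the circle action and $X$ descends to the geodesic field on $B$. We have
$$[X,e_l]=w_le_l,\qquad (w_1,w_2,w_3,w_4)=(1,1,-1,-1),$$
and $e_1,\dots,e_4$ generate the Lie algebra of $G$.

The form $\alpha=\operatorname{Re}\theta$ descends to the canonical contact form of $B$. The form $\Omega=d\theta=-2\xi_+\wedge\xi_-$ descends as well, and we write
$$\Omega=d\alpha+i\nu .$$
Since $\Omega^2=0$, we have $\nu^2=(d\alpha)^2$ and $\nu\wedge d\alpha=0$. The form $\nu$ restricts to an area form on the fibers of $B\to N$. The pair $(\alpha,\nu)$ is the stable Hamiltonian structure of \cite{CFP}.

Let $D\colon\widetilde B\to\cG=G/\C^*$ be the projection from the universal cover of $B$ to the space of oriented geodesics. Then $\Omega$ is the pullback of a holomorphic area form on $\cG$. If $v=v^u+v^s$ is the decomposition into unstable and stable parts, the formula $q(v)=\Omega(v^u,v^s)$ defines a $G$-invariant holomorphic Riemannian metric on $\cG$. Up to scale, $(\cG,q)$ is the quadric $\{x^2+y^2+z^2=1\}\subset\C^3$. It has constant non-zero curvature, and its isometry group $O(3,\C)$ has identity component $G$.

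We recall two standard facts about a non-singular flow on a closed five-manifold. First, suppose that $\Omega'$ is a closed basic complex two-form with $\Omega'^2=0$ and $\Omega'\wedge\overline{\Omega'}\neq0$. Then local transversals are complex surfaces on which $\Omega'$ is a holomorphic area form. By interior elliptic estimates, a $C^0$-bound on a basic holomorphic tensor gives bounds on all its derivatives, uniformly as the flow and $\Omega'$ vary in a $C^\infty$-compact set.

Second, suppose that $q'$ is a basic holomorphic metric with the same constant curvature as $q$. Then there is a \emph{developing map} from the universal cover to $\cG$, constant along orbits and locally isometric on transversals. It is equivariant for a holonomy representation in $O(3,\C)$. It is determined by its one-jet at a point, and it depends continuously on this jet and on the data.

\subsection{Cores}

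Let $(\lambda,\omega)$ be a stable Hamiltonian structure on a closed manifold $M$ of dimension $2k+5\geq7$, equipped with a map $\pi\colon M\to B$. Let $\varrho\colon\Gamma\to Sp(2k,\R)$ be a representation.

\begin{defi}\label{def:core}
An embedding $j\colon B\to M$ with $\pi\circ j$ homotopic to the identity is a \emph{core of type $\varrho$} if the following hold.
\begin{itemize}
\item[(C1)] $dj(X)$ is a positive multiple of $R$, and there are constants $a>0$ and $b$ such that $j^*d\lambda=a\,d\alpha$ and $j^*\omega=\nu+b\,d\alpha$.
\item[(C2)] Let $V=dj(TB)/\R R$ and let $E$ be its $\omega$-orthogonal complement. Then $A|_E$ is multiplication by a real constant.
\item[(C3)] With the connection $\nabla$ described below, $E$ is isomorphic to the flat bundle over $B$ defined by $\varrho$.
\end{itemize}
\end{defi}

By (C1) and (C2), $A$ preserves $V$, where its eigenvalues are $\mu=a/(b-i)$ and $\bar\mu$. Near $j(B)$, the eigenvalues close to $\mu$ and $\bar\mu$ remain separated from the others. Their spectral subspace, together with $R$, spans a smooth flow-invariant distribution $\cH$ of rank five. The same construction applies to every nearby stable Hamiltonian structure.

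The submanifold $j(B)$ is an integral manifold of $\cH$, with normal bundle $E$. Bott's formula $\nabla_vZ=[v,Z]\bmod\cH$ defines a connection on the normal bundle of any such integral manifold, and this is the connection in (C3). It is flow-invariant, and its parallel transport along Reeb orbits is the linearized flow.

At most one germ of five-dimensional integral manifold of $\cH$ passes through a given point. Hence two cores are disjoint or have the same image. Since $j^*\lambda-a\alpha$ is closed, the \emph{volume} of a core is
\begin{equation}\label{eq:vol}
\vol(j):=\int_Bj^*(\lambda\wedge\omega^2)=a(1+b^2)\int_B\alpha\wedge(d\alpha)^2 .
\end{equation}

\begin{defi}\label{def:adm}
The representation $\varrho$ is \emph{admissible} if it is absolutely irreducible, if
$$H^1(\Gamma;\R^{2k})=0\quad\text{and}\quad H^1(\Gamma;\mathfrak{sp}(2k,\R))=0,$$
and if $\|\varrho(\gamma)\|\leq Ce^{|\gamma|/4}$ for some constant $C$ and all $\gamma\in\Gamma$.
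\end{defi}

\subsection{Inputs from rigidity theory}

By theorems of Weil \cite{We1, We2}, every representation $\Gamma\to G$ close to the inclusion is conjugate to it by an element close to the identity. The same holds for representations $\Gamma\to Sp(2k,\R)$ close to an admissible one. We also recall that a limit of conjugates of an absolutely irreducible representation has the same character, and is therefore conjugate to it.

Finally, let $\Delta=Sp(2k,\Z[\sqrt2])$. It is a finitely presented irreducible lattice in $Sp(2k,\R)^2$, a group of real rank at least two. By a theorem of Margulis \cite[Chapter IX]{Ma},
\begin{equation}\label{eq:Marg}
H^1(\Delta;W)=0\quad\text{for every finite-dimensional real $\Delta$-module } W.
\end{equation}
We view $\Delta$ as a Zariski dense subgroup of $Sp(2k,\R)$. In particular, the $\Delta$-modules $\R^{2k}$ and $\mathfrak{sp}(2k,\R)$ are absolutely irreducible.

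\section{Persistence of cores}\label{s:persist}

This section proves Theorem \ref{thm:persist}. After an a priori estimate (Lemma \ref{lem:key}), we show that cores can be continued for a short time (Proposition \ref{prop:open}) and that cores of bounded volume converge (Proposition \ref{prop:closed}). Throughout, $(\lambda_t,\omega_t)$ is a fixed stable homotopy.

\subsection{An estimate for twisted two-forms}

For forms with values in a flat bundle, $d$ denotes the twisted differential.

\begin{lemma}\label{lem:key}
Let $\mathcal W\to B$ be a flat bundle whose holonomy has no non-zero invariant vector and has norm at most $Ce^{|\gamma|/2}$ on each $\gamma\in\Gamma$. There is a constant $C'$ such that, for every vector field $Y$ sufficiently $C^2$-close to $X$ and every $u\in\Omega^2(B;\mathcal W)$ with $\iota_Yu=0$,
$$\|u\|_{C^1}\leq C'\|du\|_{C^1}.$$
\end{lemma}

\begin{proof}
Pull everything back to $\Gamma\backslash G$, and lift $Y$ to a field with $\operatorname{Im}\theta(Y)=0$. Put $\varepsilon=\|Y-X\|_{C^2}$ and
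$$\mathcal E=\|du\|_{C^1}+\varepsilon\|u\|_{C^1}.$$
Below, all implied constants are independent of $Y$ and $u$. Since $\iota_Yu=\iota_Iu=0$, the norm $\|u\|_{C^1}$ is comparable to the largest $C^1$-norm of the sections $u_{mn}=u(e_m,e_n)$ of $\mathcal W$. Cartan's formula $L_Yu=\iota_Ydu$ gives
\begin{equation}\label{eq:transport}
\|\nabla_Yu_{mn}-(w_m+w_n)u_{mn}\|_{C^1}=O(\mathcal E).
\end{equation}
Differentiate along $e_l$ and use flatness. The section $f=\nabla_{e_l}u_{mn}$ satisfies
$$\|\nabla_Yf-wf\|_{C^0}=O(\mathcal E),\qquad w=w_l+w_m+w_n .$$
The integer $w$ is odd, so $|w|\geq1$. For small $\varepsilon$, parallel transport along an orbit of $Y$ for time $T$ has norm $O(e^{3|T|/4})$. As $f$ is bounded, we can integrate the last equation towards $+\infty$ if $w>0$, or towards $-\infty$ if $w<0$. This yields
\begin{equation}\label{eq:horiz}
\|\nabla_{e_l}u_{mn}\|_{C^0}=O(\mathcal E).
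\end{equation}

By Chow's theorem and compactness, every point of $\Gamma\backslash G$ is joined to a base point $x_0$ by a path of bounded length tangent to the span of the $e_l$. Likewise, a finite set of generators of $\Gamma$ is represented by such loops at $x_0$. By \eqref{eq:horiz}, the holonomy of each generator moves $u_{mn}(x_0)$ by $O(\mathcal E)$. There is no invariant vector, so $u_{mn}(x_0)=O(\mathcal E)$, and then $\|u_{mn}\|_{C^0}=O(\mathcal E)$.

The derivative of $u_{mn}$ along $Y$ is now $O(\mathcal E)$ by \eqref{eq:transport}. So is its derivative along $I$, because $L_Iu=0$ expresses it as a linear combination of components of $u$. Hence $\|u\|_{C^1}=O(\mathcal E)$, and for small $\varepsilon$ the term $\varepsilon\|u\|_{C^1}$ can be absorbed.
\end{proof}

\subsection{Continuation for a short time}

\begin{prop}\label{prop:open}
Let $j$ be a core of $(\lambda_{t_0},\omega_{t_0})$ of admissible type $\varrho$. For $t$ close to $t_0$, the structure $(\lambda_t,\omega_t)$ has a core of type $\varrho$ homotopic to $j$, whose image $B_t$ depends smoothly on $t$ and satisfies $B_{t_0}=j(B)$. In a fixed $C^3$-neighborhood of $j(B)$, the submanifold $B_t$ is the only integral manifold of $\cH_t$.
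\end{prop}

\begin{proof}
In this proof, ``small'' and ``close'' refer to quantities that tend to zero in $C^\infty$ as $t\to t_0$, unless another topology is specified.

\smallskip
\emph{Step 1: the integral manifold.} Identify a tubular neighborhood of $j(B)$ with a neighborhood of the zero section of the flat bundle $(E,\nabla)$. In flat local coordinates $(x,z)$, the distribution $\cH_t$ is spanned by fields
$$h_i=\partial_{x_i}+\Phi_{t,i}(x,z)\,\partial_z .$$
The zero section is an integral manifold of $\cH_{t_0}$ with Bott connection $\nabla$, so $\Phi_{t_0}=O(|z|^2)$. For a section $s$ of $E$, set
$$\eta=ds-\Phi_t(s)\in\Omega^1(B;E).$$
The graph of $s$ is an integral manifold exactly when $\eta=0$.

Choose metrics on $B$ and $E$, and consider the equation $d^*\eta=0$ for $s$. Its linearization at $s=0$, $t=t_0$ is $d^*d$, which is invertible between H\"older spaces because $E$ has no parallel section. By the implicit function theorem and elliptic regularity, it has a small smooth solution $s$ that depends smoothly on $t$. This solution is unique in a fixed $C^{2,1/2}$-neighborhood of zero, which gives the uniqueness assertion. We claim that $\eta=0$.

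Let $u\in\Omega^2(B;E)$ be the curvature of $\cH_t$ along the graph, that is, $u_{il}\,\partial_z=[h_i,h_l]$ at $z=s(x)$. Let $\Psi=(\partial_z\Phi_t)(s)$, a small $\operatorname{End}(E)$-valued one-form. Differentiating the definition of $\eta$ gives the first of the following identities, and differentiating the first gives the second:
\begin{equation}\label{eq:bianchi}
d\eta=-u+\Psi\wedge\eta,\qquad du=\Psi\wedge u+(d\Psi-\Psi\wedge\Psi)\wedge\eta .
\end{equation}
Let $Y$ be the projection to $B$ of the Reeb field along the graph, rescaled so that $\alpha(Y)=1$. It is close to $X$. The Reeb field lies in $\cH_t$ and preserves $\cH_t$, so $\iota_Yu=0$. Lemma \ref{lem:key} and the second identity in \eqref{eq:bianchi} give
$$\|u\|_{C^1}\leq o(1)\,\|\eta\|_{C^1}.$$
On the other hand, $H^1(B;E)=H^1(\Gamma;\R^{2k})=0$ and $d^*\eta=0$. Hodge theory and the Schauder estimates then give $\|\eta\|_{C^1}\leq C\|d\eta\|_{C^1}$. With the first identity in \eqref{eq:bianchi}, we obtain $\|\eta\|_{C^1}\leq o(1)\|\eta\|_{C^1}$. Thus $\eta=0$ for $t$ close to $t_0$.

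Let $B_t$ be the graph of $s$, which we identify with $B$. It is invariant, and $Y$ directs the Reeb flow on it. The flow of $Y$ is Anosov, with a splitting $V=TB_t/\R Y=E^u\oplus E^s$ and rates close to $\pm1$. We will use the following consequence several times.
\begin{itemize}
\item[($*$)] If the flow of $Y$ lifts to a bundle $\mathcal W$ with growth $O(e^{3|T|/4})$, then every continuous invariant section of $V^*\otimes\mathcal W$ vanishes.
\end{itemize}
To see this, evaluate the section on $E^s$ and flow forward, then on $E^u$ and flow backward.

\smallskip
\emph{Step 2: the structure induced on $B_t$.} The bundle $V\otimes\C$ is the sum of the spectral subspaces for the eigenvalues near $\mu$ and near $\bar\mu$. Each is a symplectic plane, on which the self-adjoint operator $A$ must be scalar. The resulting eigenvalue $\mu_t$ is a smooth invariant function, so it is constant by ($*$). Therefore $d\lambda_t-\bar\mu_t\omega_t$ is a closed basic form of rank two on $B_t$. A constant multiple $\Omega_t$ of it is close to $\Omega$, and defines a transverse complex structure.

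The flow is complex linear on $V$, so $E^u$ and $E^s$ are complex lines. They are of class $C^1$, because the flow contracts $\mathbb P(V)$ near $E^u$ at a rate close to $2$, while the rates on the base are close to $1$, and similarly for $E^s$ (see \cite{HPS}, or \cite[Section 2]{CFP}). The $\bar\partial$-derivative of the line field $E^u$ is a continuous invariant section of $\Hom(\overline V\otimes E^u,V/E^u)$. The flow contracts this bundle at a rate close to $1$ or faster, so the section vanishes. Thus $E^u$ is holomorphic, and likewise $E^s$.

It follows that $q_t(v)=\Omega_t(v^u,v^s)$ is a basic holomorphic metric. It is $C^0$-close to $q$, and therefore $C^\infty$-close. Its curvature is constant by ($*$). After multiplying $\Omega_t$ by a constant close to $1$, this curvature equals that of $q$. We obtain a developing map $D_t$, close to $D$ on compact sets, with $D_t^*\Omega=\Omega_t$ and with holonomy close to the inclusion $\Gamma\subset G$. By Weil's theorem we may assume that the holonomy is the inclusion.

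For $x\in\widetilde B$, let $\psi(x)$ be the unit tangent vector of the oriented geodesic $D_t(x)$ at the point nearest to the foot point of $x$. The map $\psi$ is equivariant and satisfies $D\circ\psi=D_t$. It descends to a map $B_t\to B$ close to the identity, hence to a diffeomorphism. Put $j_t=\psi^{-1}$, regarded as a map to $M$. Then $j_t^*d\lambda_t$ and $j_t^*\omega_t$ are real linear combinations of $d\alpha$ and $\nu$. Integrate them over a fiber of $B\to N$. Since $d\lambda_t$ is exact and $[\omega_t]$ is constant, the coefficients of $\nu$ are $0$ and $1$ respectively. The sign conditions in (C1) are open, so (C1) holds.

\smallskip
\emph{Step 3: the normal bundle.} The Bott connection of $B_t$ is $\nabla'=\nabla-\Psi$. It is close to $\nabla$, so its parallel transport along orbits of $Y$ is $O(e^{|T|/3})$. Identify the normal bundle with the $\omega_t$-orthogonal complement of $V$, which is the remaining spectral subspace of $A$. The restrictions of $\omega_t$ and $A$ to it are invariant tensors. Their $\nabla'$-derivatives vanish by ($*$), so both are parallel.

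In particular, the curvature $u'$ of $\nabla'$ takes values in the bundle $\mathfrak{sl}(E)$ of trace-free endomorphisms. It satisfies $\iota_Yu'=0$, since $\nabla'$ is invariant under its own parallel transport along $Y$. The Bianchi identity reads $du'=[\Psi\wedge u']$. By Schur's lemma the flat bundle $\mathfrak{sl}(E)$ has no parallel section, so Lemma \ref{lem:key} applies to it and gives $u'=0$.

The holonomy of $\nabla'$ is close to $\varrho$ and preserves a symplectic form close to one preserved by $\varrho$. The latter is a multiple of the standard form, by absolute irreducibility. After a small conjugation the holonomy therefore lies in $Sp(2k,\R)$, and it is conjugate to $\varrho$ by Weil's theorem. This proves (C3). The parallel endomorphism $A$ of the normal bundle commutes with the holonomy, so it is a real constant. This proves (C2).
\end{proof}

\subsection{Compactness}

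\begin{prop}\label{prop:closed}
Let $t_n\to t_0$, and let $j_n$ be cores of $(\lambda_{t_n},\omega_{t_n})$ of the same admissible type $\varrho$ and of bounded volume. Along a subsequence, the images $B_n=j_n(B)$ converge in $C^\infty$ to the image of a core of $(\lambda_{t_0},\omega_{t_0})$ of type $\varrho$, which is homotopic to $j_n$ for large $n$.
\end{prop}

\begin{proof}
We pass to subsequences without mention, and omit the index $t_0$.

\smallskip
\emph{Step 1: convergence of the submanifolds.} Let $a_n,b_n$ be the constants in (C1). Fix a closed geodesic of length $\ell$ in the class of a non-trivial element of $[\Gamma,\Gamma]$. Its image under $j_n$ is a closed Reeb orbit of period $a_n\ell$. Periods of closed orbits are bounded below uniformly in $t$, so $a_n$ is bounded away from zero. By \eqref{eq:vol}, we may assume that $a_n\to a>0$ and $b_n\to b$. The limit eigenvalue $\mu=a/(b-i)$ is not real.

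The $B_n$ accumulate only on the compact set where the eigenvalues of $A$ are $\mu,\mu,\bar\mu,\bar\mu$ and $2k$ real numbers. Near this set, the distributions $\cH_{t_n}$ are defined and converge smoothly to $\cH$. The form $\lambda\wedge\omega^2$ does not vanish on $\cH$, so the Riemannian volumes of the $B_n$ are bounded.

Cover the set by finitely many small boxes in which $\cH$ is almost horizontal. The local sheets of $B_n$ are graphs of a definite size. They solve $ds=\Phi_{t_n}(s)$, so all their derivatives are bounded, and their number is bounded by the volume. Hence the sheets converge smoothly. Two limit sheets coincide or are disjoint, so their union is a closed connected integral manifold $B_\infty$ of $\cH$. For large $n$, the tubular projection $B_n\to B_\infty$ is a covering. It has degree one, because $\pi|_{B_n}$ has degree one and factors through it up to homotopy. We use it to identify $B_n$ with $B_\infty$.

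Condition (C2) passes to the limit. The Bott connections converge, so the limit connection is flat, and its holonomy is a limit of conjugates of $\varrho$. It remains to parametrize $B_\infty$ so that (C1) holds.

\smallskip
\emph{Step 2: the transverse metrics are bounded.} The forms
$$\Omega_n=(j_n)_*\Omega=\frac{d\lambda_{t_n}}{a_n}+i\Big(\omega_{t_n}-\frac{b_n}{a_n}\,d\lambda_{t_n}\Big)$$
converge on $B_\infty$ to a form $\Omega_\infty$, which defines a transverse complex structure. The metrics $q_n=(j_n)_*q$ are basic and holomorphic. Their discriminant with respect to $\Omega_n$ is a fixed non-zero constant.

Suppose that $\|q_n\|_{C^0}\to\infty$. Then $q_n/\|q_n\|_{C^0}$ converges to a basic holomorphic quadratic form that is not identically zero and has zero discriminant. Outside a set of measure zero, this form is the square of a non-zero covector, which is invariant up to sign. By Poincar\'e recurrence, this covector has Lyapunov exponent zero almost everywhere. The linearized flow on $V$ is complex linear of rank two and preserves $\Omega_\infty$. Hence all Lyapunov exponents of the limit flow vanish, for the probability measure $m$ proportional to $\lambda\wedge(d\lambda)^2$.

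Let $m_n$ be the corresponding measure on $B_n$. Since $j_n^*\lambda_{t_n}-a_n\alpha$ is closed, the mean of $(j_n)_*\alpha$ on the Reeb field is $1/a_n$. This number is the integrated top Lyapunov exponent of $m_n$. By subadditivity, for every $T>0$,
$$\frac1T\int\log\|d\varphi^n_T|_V\|\,dm_n\geq\frac1{a_n},$$
where $\varphi^n$ is the Reeb flow on $B_n$. Let $n\to\infty$ and then $T\to\infty$. The integrated top exponent of $m$ is at least $1/a>0$, a contradiction.

\smallskip
\emph{Step 3: the parametrization.} By Step 2, the $q_n$ converge smoothly to a basic holomorphic metric with the same curvature as $q$. The developing maps $D_n=D\circ\tilde\jmath_n^{\,-1}$ are equivariant for the inclusion $\Gamma\subset G$. Choose $g_n\in G$ so that the one-jets of $g_nD_n$ converge at one point. Then the maps $g_nD_n$ converge, and so do their holonomies $\gamma\mapsto g_n\gamma g_n^{-1}$. As $\Gamma$ is non-elementary, the sequence $g_n$ is bounded. So we may assume that $D_n$ converges to a $\Gamma$-equivariant map $D_\infty$, with $D_\infty^*\Omega=\Omega_\infty$.

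For $x\in\widetilde B_\infty$, let $\psi_0(x)$ be the unit tangent vector of the geodesic $D_\infty(x)$ at the point nearest to the foot point of $\tilde\pi(x)$. Here we take $\pi$ smooth, as we may. This defines a map $\psi_0\colon B_\infty\to B$ that sends orbits into orbits and satisfies $\psi_0^*\Omega=\Omega_\infty$. It is the limit of the maps defined in the same way by $D_n$, which are homotopic to $j_n^{-1}$ by sliding along geodesics.

The form $\zeta=\lambda-a\psi_0^*\alpha$ is closed. Let $L(x,T)$ be the integral of $\psi_0^*\alpha$ over the Reeb segment of duration $T$ starting at $x$. In the universal cover, $\psi_0$ maps this segment into a single geodesic, with signed displacement $L(x,T)$. Since $\psi_0$ lifts to a quasi-isometry, the endpoints of the segment are at distance $O(|L|+1)$. The integral of $\zeta$ over the segment is therefore $O(|L|+1)$, and so
$$T\leq C\big(|L(x,T)|+1\big).$$
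Fix $T$ so large that $L(\cdot,T)$ vanishes nowhere. Its mean with respect to $m$ is $T/a$, so it is positive everywhere.

Let $\psi(x)$ be obtained by moving $\psi_0(x)$ along the geodesic flow for the time $\frac1T\int_0^TL(x,\tau)\,d\tau$. Then
$$\psi^*\Omega=\Omega_\infty,\qquad \psi^*\alpha(R)=L(\cdot,T)/T>0 .$$
Thus $\psi$ is a local diffeomorphism. It is homotopic to $j_n^{-1}$, so it is a diffeomorphism, and $\psi^{-1}$ is the required core.
\end{proof}

\subsection{Proof of Theorem \ref{thm:persist}}

Write $\dot\omega_t=d\beta_t$ for a smooth family of one-forms $\beta_t$. Let $B_t$ be a smooth family of images of cores, with variation field $Z$. We claim that
\begin{equation}\label{eq:gron}
\Big|\frac{d}{dt}\vol(B_t)\Big|\leq C\vol(B_t),
\end{equation}
where $C$ depends only on the stable homotopy. Indeed, by Stokes' theorem,
$$\frac d{dt}\int_{B_t}\lambda_t\wedge\omega_t^2=\int_{B_t}\dot\lambda_t\wedge\omega_t^2+2\beta_t\wedge d\lambda_t\wedge\omega_t+\iota_Z(d\lambda_t\wedge\omega_t^2).$$
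The last term vanishes on $B_t$, because it is annihilated by the Reeb field, which is tangent to $B_t$. By (C1), $d\lambda_t\wedge\omega_t=(\operatorname{Re}\mu_t)\,\omega_t^2$ on $B_t$. The integrand is therefore
$$\big(\dot\lambda_t(R_t)+2(\operatorname{Re}\mu_t)\beta_t(R_t)\big)\,\lambda_t\wedge\omega_t^2 .$$
As $|\mu_t|\leq\sup_M\|A_t\|$, this proves \eqref{eq:gron}.

Let $\mathcal T$ be the set of $t$ for which $(\lambda_t,\omega_t)$ has $m$ cores with distinct images, the $i$-th being homotopic to $j_i$, of the same type, and of volume at most $e^{Ct}\vol(j_i)$. It contains $0$.

The set $\mathcal T$ is closed by Proposition \ref{prop:closed}. The limit cores have distinct images: two sequences converging to the same core would eventually coincide, by the uniqueness in Proposition \ref{prop:open}. If $t_0\in\mathcal T$ and $t_0<1$, then Proposition \ref{prop:open} and \eqref{eq:gron} show that $\mathcal T$ contains all slightly larger $t$. Hence $\max\mathcal T=1$. \hfill\qedsymbol

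\section{Classes without Morse--Bott representatives}\label{s:constr}

We first show that a suitable pair of cores prevents a structure from being Morse--Bott (Proposition \ref{prop:obs}). We then produce such pairs in flat $F$-bundles over $B$. This requires a group of Hamiltonian diffeomorphisms with two rigid fixed points (Proposition \ref{prop:group}), and a hyperbolic manifold whose fundamental group maps to it in a controlled way (Proposition \ref{prop:mfd}).

\subsection{An obstruction from two cores}

\begin{prop}\label{prop:obs}
Suppose that $(\lambda,\omega)$ has homotopic cores $j_1,j_2$ of types $\varrho_1,\varrho_2$, and that some $\gamma\in\Gamma$ satisfies $\varrho_1(\gamma)=1$ and $\varrho_2(\gamma)\neq1$. Then $(\lambda,\omega)$ is not Morse--Bott.
\end{prop}

\begin{proof}
Assume that it is. Let $\widetilde M$ be the $\Gamma$-cover of $M$ induced by $\pi$. The centralizer $\Gamma_0$ of $\gamma$ is infinite cyclic. Put $\widehat M=\Gamma_0\backslash\widetilde M$ and $\widehat B=\Gamma_0\backslash\widetilde B$. A homotopy from $j_1$ to $j_2$ lifts equivariantly, and induces a proper homotopy between maps $\hat\jmath_1,\hat\jmath_2\colon\widehat B\to\widehat M$. The axis of $\gamma$, oriented in the direction of translation, defines an embedded closed orbit $c\subset\widehat B$ that generates $\pi_1\widehat B$.

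Let $T>0$ be the Reeb time in which the lift of this axis to the first core is translated by $\gamma$. The space
$$\Gamma_0\backslash\{x\in\widetilde M\mid\varphi_T(x)=\gamma x\}$$
maps injectively onto an open and closed subset of $\Fix(\varphi_T)$. It is therefore a compact submanifold of $\widehat M$. Let $\Sigma$ be its component containing $\hat\jmath_1(c)$.

The only orbit of the geodesic flow on $\widetilde B$ that $\gamma$ translates forward is its oriented axis. Hence $\hat\jmath_i^{\,-1}(\Sigma)\subset c$ for $i=1,2$. At a point of $\Sigma\cap\hat\jmath_i(\widehat B)$, the map $d\varphi_T$ fixes $R$, is hyperbolic on $V$, and is conjugate to $\varrho_i(\gamma)^{-1}$ on $E$.

For $i=1$ this gives $T\Sigma=\R R\oplus E$. So $\dim\Sigma=2k+1$, and $\hat\jmath_1$ is transverse to $\Sigma$ with $\hat\jmath_1^{\,-1}(\Sigma)=c$. For $i=2$ the kernel of $d\varphi_T-\mathrm{id}$ would have dimension less than $2k+1$. Thus $\hat\jmath_2^{\,-1}(\Sigma)$ is empty.

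Now make the proper homotopy transverse to $\Sigma$, relative to its ends. The preimage of $\Sigma$ is a compact surface in $\widehat B\times[0,1]$ with boundary $c\times\{0\}$. This is impossible, since $c$ generates $H_1(\widehat B;\Z/2)=\Z/2$.
\end{proof}

\subsection{A Hamiltonian action with two rigid fixed points}

Let $\B\subset\R^{2k}$ be an open ball, and let $p_1,p_2$ be distinct points of $\B$. We work in the universal cover $\widetilde\Ham_c(\B)$, whose elements are homotopy classes of isotopies generated by compactly supported Hamiltonians.

\begin{prop}\label{prop:group}
There is a finitely generated subgroup $Q\subset\widetilde\Ham_c(\B)$ fixing $p_1$ and $p_2$, whose derivative representations $\varrho_1,\varrho_2$ at these points have the following properties.
\begin{enumerate}
\item The image of $(\varrho_1,\varrho_2)$ is $\Delta\times\Delta$.
\item $H^1(Q;W)=0$ for $W=\R^{2k}$ and $W=\mathfrak{sp}(2k,\R)$, with $Q$ acting through either $\varrho_i$.
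\end{enumerate}
\end{prop}

\begin{proof}
Choose balls $U_i$ centered at $p_i$, with disjoint closures contained in $\B$. Put $O=\B\setminus(\overline U_1\cup\overline U_2)$ and $\B^*=\B\setminus\{p_1,p_2\}$. Fix a finite presentation of $\Delta$. Each generator is the time-one map of a time-dependent quadratic Hamiltonian. Centering these Hamiltonians at $p_i$ and cutting them off inside $U_i$, we get a finite set $S_i\subset\widetilde\Ham_c(\B)$. Let $U_i'\subset U_i$ be a smaller ball on which the elements of $S_i$ and their inverses are linear.

Each relator, evaluated on $S_i$, gives an element $r$ that acts as the identity near $p_1$ and $p_2$. Let $x\in S_i$ be represented by the isotopy $x_\tau$ with Hamiltonian $H_\tau$. The commutator $[r,x]$ is represented by the isotopy $y_\tau=rx_\tau r^{-1}x_\tau^{-1}$. Its Hamiltonian is $H_\tau\circ r^{-1}-H_\tau\circ y_\tau^{-1}$, which vanishes near $p_1$ and $p_2$. So the finitely many commutators $[r,x]$ come from $\widetilde\Ham_c(\B^*)$.

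Choose finitely many $h_1,\dots,h_l\in\widetilde\Ham_c(\B^*)$ such that every point of the compact set $\bigcup_i\overline U_i\setminus U_i'$ is sent into $O$ by one of them. A point of $U_i'\setminus\{p_i\}$ is sent into this compact set by some word in $S_i$, because $\Delta$ has no bounded orbit in $\R^{2k}\setminus\{0\}$. Consequently, $\B^*$ is covered by open sets each of which is mapped into $O$ by an element of the group generated by $S_1$, $S_2$ and $h_1,\dots,h_l$.

By Banyaga's fragmentation lemma \cite{Ba}, each of the elements $h_1,\dots,h_l$ and $[r,x]$ is a finite product of isotopies supported in members of this cover. We call these isotopies \emph{fragments}. Let $Q$ be generated by $S_1$, $S_2$ and the fragments. Property (1) is clear.

To prove (2), let $Q$ act on $W$ through $\varrho_1$, say, and let $u\colon Q\to W$ be a cocycle. Its restriction to $\ker\varrho_1$ is a homomorphism, and
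$$u(gfg^{-1})=\varrho_1(g)u(f)\qquad\text{for } f\in\ker\varrho_1,\ g\in Q .$$
If $f\in\ker\varrho_1$ commutes with $S_1$, then $u(f)$ is $\Delta$-invariant, hence zero. This applies to the elements of $S_2$. It also applies to a conjugate of each fragment, namely one supported in $O$. So $u$ vanishes on $S_2$ and on all fragments.

For a relator $r$ in $S_1$ and any $x\in S_1$, we get
$$0=u([r,x])=u(r)-\varrho_1(x)u(r).$$
Thus $u(r)$ is $\Delta$-invariant, and $u(r)=0$. The values of $u$ on $S_1$ therefore define a cocycle of $\Delta$, which is a coboundary by \eqref{eq:Marg}. Coboundaries vanish on $\ker\varrho_1$. After subtracting this one, $u$ vanishes on all generators of $Q$.
\end{proof}

\subsection{Hyperbolic manifolds over a given group}

To control the growth of our representations we use shadows. The following statement is contained in the work of Turaev \cite[Chapter IX]{Tu} and Costantino--Thurston \cite[Section 3, in particular Proposition 3.33]{CT}.

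\begin{theorem}[\cite{Tu, CT}]\label{thm:shadow}
A compact oriented four-manifold $\mathcal X$ with handles of index at most two collapses onto a closed simple two-dimensional polyhedron $P$. This gives a map $p\colon\partial\mathcal X\to P$.

Let $\mathcal C$ be a generic finite family of closed curves in $P$. Assume that $\operatorname{Sing}(P)\cup\mathcal C$ is a connected graph with at least one vertex, whose complement is a union of discs. Attaching an annulus to $P$ along each curve gives a shadow of a link in $\partial\mathcal X$. Let $L$ be the union of this link and of one circle fiber over each disc. Then $\partial\mathcal X\setminus L$ is hyperbolic, and is a union of isometric blocks, one for each vertex of the graph. A block is made of two regular ideal octahedra and is bounded by four totally geodesic thrice-punctured spheres. The blocks are glued along these spheres according to the edges of the graph.
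\end{theorem}

In this description, up to a homotopy of $p$, each block lies over a thin neighborhood of the four half-edges at its vertex, and each cusp lies over a thin neighborhood of the corresponding curve or disc.

\begin{prop}\label{prop:mfd}
Let $Q$ be a finitely generated group with a word length $|\cdot|_Q$. Let $W_1,\dots,W_l$ be non-trivial absolutely irreducible real $Q$-modules with $H^1(Q;W_i)=0$, each with an invariant non-degenerate symmetric or skew-symmetric form. For every $\delta>0$, there are a closed oriented hyperbolic manifold $N=\Gamma\backslash\mathbb H^3$ and an epimorphism $\phi\colon\Gamma\to Q$ such that:
\begin{enumerate}
\item $H^1(\Gamma;W_i)=0$ for all $i$;
\item $|\phi(\gamma)|_Q\leq\delta|\gamma|+C$ for some $C$ and all $\gamma\in\Gamma$;
\item $\phi$ factors through the map induced by a continuous map from $N$ to a finite two-complex.
\end{enumerate}
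\end{prop}

\begin{proof}
\emph{Step 1: killing the cohomology.} Choose a closed oriented surface $S$ with an epimorphism $\pi_1S\to Q$. The groups $H^1(S\times S^1;W_i)$ have dimension $-\chi(S)\dim W_i$, which is even. We will reduce these dimensions to zero by integral surgeries on knots that map trivially to $Q$.

Let $N'$ be the manifold at some stage, with its epimorphism $\pi_1N'\to Q$, and let $c$ be such a knot, with meridian $\mathfrak m$ and longitude $\mathfrak l$. Fix a module $W=W_i$. The cohomology $H^1$ of the boundary torus of the knot exterior is $W\oplus W$, by evaluation on $\mathfrak m$ and $\mathfrak l$. Its cup product pairing is $\langle x,y'\rangle-\langle y,x'\rangle$. By Poincar\'e--Lefschetz duality, the image $\mathcal L$ of $H^1$ of the exterior is its own orthogonal. Put $\mathcal L_\varepsilon=\{(x,y)\mid x+\varepsilon y=0\}$, which is also its own orthogonal. If $N'_n$ is the filling of slope $n\mathfrak m+\mathfrak l$, then
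$$\dim H^1(N'_n;W)-\dim H^1(N';W)=\dim(\mathcal L\cap\mathcal L_{1/n})-\dim(\mathcal L\cap\mathcal L_0).$$
For large $n$, this difference is at most zero by semicontinuity. If the form on $W$ is skew, the pairing on $W\oplus W$ is symmetric. The parity of $\dim(\mathcal L\cap\mathcal L_\varepsilon)$ is then independent of $\varepsilon$, so the dimension of $H^1$ stays even.

We have $\mathcal L\cap\mathcal L_0=0\oplus U$, where $U=\{u(c)\mid u\in H^1(N';W)\}$. If $(-\varepsilon y,y)\in\mathcal L$ with $\varepsilon\neq0$, pairing with $0\oplus U$ gives $y\in U^\perp$. Letting $\varepsilon\to0$, we see that $\dim(\mathcal L\cap\mathcal L_\varepsilon)\leq\dim(U\cap U^\perp)$ for small $\varepsilon\neq0$. So the dimension of $H^1$ drops strictly, provided that $U$ is not isotropic.

Suppose that $Z=H^1(N';W)\neq0$. Evaluation defines an equivariant homomorphism from $\ker(\pi_1N'\to Q)$ to $\Hom(Z,W)=Z^*\otimes W$. The real span of its image is a submodule, so by absolute irreducibility it has the form $Z_0\otimes W$. A class in $Z$ annihilated by $Z_0$ comes from $H^1(Q;W)=0$. Hence $Z_0=Z^*$, and the image is a Zariski dense subgroup of $\Hom(Z,W)$. The linear maps with non-isotropic image form a Zariski open set. This set is not empty, because $\dim Z\geq2$ in the skew case. We can thus choose $c$ so that $U$ is not isotropic.

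After finitely many surgeries we reach a manifold $N_1$ with $H^1(N_1;W_i)=0$ for all $i$. It bounds a four-manifold $\mathcal X$ obtained from $S\times D^2$ by attaching two-handles, and the map $\pi_1N_1\to Q$ factors through $\pi_1\mathcal X$.

\smallskip
\emph{Step 2: a fine hyperbolic link.} Let $p\colon N_1\to P$ be as in Theorem \ref{thm:shadow}. Give $P$ a piecewise Euclidean metric. There is a constant $c_0$ such that, for small $\varepsilon$, any subset of diameter at most $\varepsilon$ is contractible within a subset of diameter at most $c_0\varepsilon$.

Given a small $\varepsilon$, cover $P$ by finitely many embedded discs of diameter at most $\varepsilon$, using discs that lie in two sheets near the singular set. Let $\mathcal C$ consist of their boundaries in general position, together with further small circles added to make the graph connected. Then the hypotheses of Theorem \ref{thm:shadow} hold, and all the curves, edges and complementary discs have diameter at most $\varepsilon$.

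Let $L\subset N_1$ be the resulting link. Let $N$ be obtained by filling each cusp of $N_1\setminus L$ along the slope $n\mathfrak m+\mathfrak l$, with $n$ large. The image under $p$ of each cusp torus has diameter $O(\varepsilon)$. So $p$ extends from the link exterior to a map $p_N\colon N\to P$ that sends each filling torus to a set of diameter $O(\varepsilon)$. This defines the epimorphism $\phi$ and gives (3).

The group $H^1(N;W_i)$ is the subspace of the cohomology of the exterior defined by the equations $u(\mathfrak m)+u(\mathfrak l)/n=0$, one for each cusp. As $n\to\infty$ these equations converge to those defining $H^1(N_1;W_i)=0$. This gives (1) for large $n$.

Truncate the blocks by fixed small horoballs at the vertices of the octahedra. By Thurston's Dehn filling theorem \cite{Th}, for large $n$ the manifold $N$ is hyperbolic, and its metric on the union of the truncated blocks is $2$-bi-Lipschitz to the original one. All blocks are isometric, so there is a \emph{universal} $r>0$ with the following property. A path of length at most $r$ in $N$ lies in two adjacent blocks, or in the union of one filling torus and the blocks that touch it. In both cases its image under $p_N$ has diameter at most $c_1\varepsilon$, where $c_1$ depends only on $P$.

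Cut the geodesic from $o$ to $\gamma o$ into at most $|\gamma|/r+1$ such paths. In the cover of $P$ with deck group $Q$, the element $\phi(\gamma)$ then moves a base point by at most $c_1\varepsilon(|\gamma|/r+1)$. By the \v{S}varc--Milnor lemma, this distance controls $|\phi(\gamma)|_Q$, with constants that do not depend on $\varepsilon$. Taking $\varepsilon$ small gives (2).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $Q$ be the group of Proposition \ref{prop:group}. Apply Proposition \ref{prop:mfd} to its four modules, with the symplectic form on $\R^{2k}$ and the Killing form on $\mathfrak{sp}(2k,\R)$. For small $\delta$, the representations $\varrho_i\circ\phi$ of $\Gamma$ are admissible, and we denote them again by $\varrho_i$. The manifold $N$ depends only on $k$. Since $\phi$ is onto, there is $\gamma\in\Gamma$ with $\varrho_1(\gamma)=1$ and $\varrho_2(\gamma)\neq1$.

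Given $m\geq1$, choose $m$ disjoint Darboux balls in $F$. Let $\Gamma$ act on each of them by a rescaled copy of its action on $\B$, and trivially elsewhere. On the flat bundle
$$\pi\colon M_m=\Gamma\backslash(\widetilde B\times F)\longrightarrow B,$$
the forms $\lambda=\alpha$ and $\omega=\nu+\omega_F$ define a stable Hamiltonian structure.

\smallskip
\emph{The underlying manifold.} The flat bundle with fiber $\B$ is pulled back from a two-complex, and its holonomy lifts to the universal cover of the structure group $\Ham_c(\B)$. It is therefore trivial as a $\Ham_c(\B)$-bundle. This identifies $M_m$ with $M=B\times F\cong N\times S^2\times F$, by a map over $B$ that is symplectic on the fibers and is the obvious one outside the balls.

We compare $(\lambda,\omega)$ with the product structure $(\alpha,\nu+\omega_F)$ on $B\times F$. The latter is Morse--Bott, since closed geodesics of $N$ are non-degenerate. The difference of the two-forms is closed, is compactly supported in the product of $B$ with the balls, and vanishes on the fibers. Hence it is exact. Each of the two-forms is the sum of $\nu$ and of the fiberwise form extended by zero on the horizontal spaces of a connection. Interpolating linearly between the two connections gives a homotopy through forms of maximal rank.

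\smallskip
\emph{No Morse--Bott representative.} On $M_m$, the endomorphism $A$ vanishes on the fibers and has eigenvalues $\pm i$ on the horizontal spaces. So $\cH$ is the flat connection. The images of cores of type $\varrho_i$ are exactly the sections given by fixed points of $\Gamma$ whose derivative representation is conjugate to $\varrho_i$.

The points $p_1$ and $p_2$ in one of the balls give cores of types $\varrho_1$ and $\varrho_2$. They are homotopic, being sections of a bundle of balls. By Theorem \ref{thm:persist}, every structure stably homotopic to $(\lambda,\omega)$ has homotopic cores of these two types. By Proposition \ref{prop:obs}, no such structure is Morse--Bott.

\smallskip
\emph{Infinitely many classes.} The set of fixed points of $\Gamma$ in $F$ with derivative representation conjugate to $\varrho_1$ is closed. It is also discrete, because an accumulation of fixed points would produce an invariant tangent vector. So it is finite, and it has at least $m$ elements. By Theorem \ref{thm:persist}, applied in both directions, the number of images of cores of type $\varrho_1$ is invariant under stable homotopy. As $m$ varies, this number takes infinitely many values. \hfill\qedsymbol

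\medskip
We close with two remarks on the scope of the result.

\begin{Remark}\label{rem:five}
The proof needs a five-dimensional core with a normal bundle of positive rank, so it says nothing about dimension five. We do not know whether every stable Hamiltonian structure on a closed five-manifold is stably homotopic to a Morse--Bott one.
\end{Remark}

\begin{Remark}
Theorem \ref{thm:main} does not exclude the existence of symplectic field theory for these structures. It shows that the theory cannot be obtained by passing to a Morse--Bott representative of the stable homotopy class. A general construction must treat orbits that are not Morse--Bott directly, or use perturbations that leave the class, as was suggested in \cite{CFP}.
\end{Remark}

\end{document}
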